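\documentclass[a4paper,12pt]{report}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\kk}{\overline{\kappa}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{$\C$-uniruled hypersurfaces and torus actions:\\
a structure theorem for smooth affine varieties}
\author{Claude}
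\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

We prove a structure theorem for smooth complex affine varieties of arbitrary
dimension $n$. Theorem \ref{main} says that such a variety $X$ is either
$\C$-uniruled, or it contains a $\C$-uniruled hypersurface $Z$, possibly empty,
such that a finite \'etale cover of $X\setminus Z$ carries an effective action
of a torus of dimension $n-\kk(X\setminus Z)$. Here $\kk$ is the logarithmic
Kodaira dimension.

It follows that a smooth affine variety without parametric curves is, up to a
finite \'etale cover, a Seifert torus bundle over a base of dimension $\kk(X)$.
It also follows that a smooth affine variety with nonzero Euler characteristic,
for instance an exotic affine space, contains a parametric curve unless it is of
log general type.

In the first Chapter we state the results and reduce to the case in which every
$\C$-uniruled hypersurface lies in the zero set of a logarithmic pluricanonical
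form. In the second Chapter we find $\C$-uniruled hypersurfaces as
non-properness sets of evaluation maps. When this construction gives nothing, we
show that $X$ is swept out by tori (Theorem \ref{tori}). In the last Chapter we
prove that the space of these tori is an \'etale cover.

\chapter{$\C$-uniruled sets and logarithmic forms}

In this Chapter we state the main theorem, collect the facts about parametric
curves and logarithmic forms which we need, and make the first reduction.

All varieties are complex. Unless stated otherwise, $X\subset\C^N$ is a smooth
irreducible affine variety of dimension $n\geq1$. A point is \textit{very
general} if it lies outside a suitable countable union of proper closed subsets.

\section{Introduction}

We use the terminology of \cite{la}. A \textit{parametric curve of degree at
most $d$} is the image of a nonconstant polynomial map $\C\to\C^N$ of degree at
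most $d$. An affine set is \textit{$\C$-uniruled} if it is covered by parametric
curves of bounded degree. A \textit{hypersurface} in $X$ is a closed subset of
pure codimension one.

Jelonek and Laso\'n showed that $\C$-uniruled sets arise in two ways: as the set
$\s_f$ of points at which a polynomial map $f$ is not proper, and as sets of
fixed points of group actions (see \cite{je,la}). In both cases the map or the
action is given in advance. We ask which affine varieties are forced to contain
$\C$-uniruled sets by their own geometry. Outside log general type, the only
obstruction to the existence of a $\C$-uniruled hypersurface turns out to be a
torus action.

\begin{theorem}\label{main}
Let $X$ be a smooth irreducible affine variety of dimension $n$ which is not
$\C$-uniruled. Then there exist
\begin{enumerate}
\item a $\C$-uniruled hypersurface $Z\subset X$, possibly reducible or empty,
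\item a connected finite \'etale cover $X'\to X\setminus Z$,
\item an effective action of the torus $(\C^*)^r$ on $X'$, where
$r=n-\kk(X\setminus Z)$.
\end{enumerate}
General orbits are closed, and their images are fibers of the logarithmic Iitaka
fibration of $X\setminus Z$.
\end{theorem}

No torus of larger dimension can act effectively on $X'$, by Lemma
\ref{invariant}. The following consequences are proved in section \ref{cons}.

\begin{corollary}\label{nocurves}
If $X$ contains no parametric curve, then $\kk(X)\geq0$, and a torus of
dimension $n-\kk(X)$ acts on a connected finite \'etale cover of $X$ with closed
orbits and finite stabilizers.
\end{corollary}

\begin{corollary}\label{zero}
If $\kk(X)=0$, then exactly one of the following holds:
\begin{enumerate}
\item $X$ contains a nonempty $\C$-uniruled hypersurface,
\item there is a finite \'etale map $(\C^*)^n\to X$.
\end{enumerate}
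\end{corollary}

\begin{corollary}\label{euler}
Suppose that $\kk(X)<n$ and that the topological Euler characteristic $\chi(X)$
is not zero. Then $X$ contains a parametric curve. If moreover
$0\leq\kk(X)\leq2$, then $X$ contains a nonempty $\C$-uniruled hypersurface.
\end{corollary}

\begin{example}
The surface $X=\{xy\neq1\}\subset\C^2$ has $\kk(X)=0$ and contains the line
$Z=\{x=0\}$, so no finite \'etale cover of it is a torus. The functions $x$ and
$xy-1$ identify $X\setminus Z$ with $(\C^*)^2$. On the other hand, the quotient
of $(\C^*)^2$ by the involution $(x,y)\mapsto(-x,y^{-1})$ contains no parametric
curve and is not a torus. So neither $Z$ nor the cover can be omitted from
Theorem \ref{main}.
\end{example}

For surfaces, results of this kind come from the classification of open surfaces
by Miyanishi--Sugie, Kawamata, Fujita, Miyanishi--Tsunoda and others (see
\cite{fu,ka79,mi}). Parametric curves on log K3 surfaces were studied by Chen
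and Zhu \cite{cz}.

In higher dimension the two extreme values of $\kk$ were treated recently. Chen
and Tseng \cite{ct} proved the logarithmic bend-and-break conjecture of Keel and
McKernan \cite{km}, and it follows that $X$ is $\C$-uniruled if
$\kk(X)=-\infty$. For $\kk(X)=n$, the work of OpenAI on Vojta's conjecture
\cite{oai} confines parametric curves to a proper closed subset; we do not use
this result. Theorem \ref{main} concerns the whole range $0\leq\kk(X)<n$ in
between. A projective counterpart of Corollary \ref{nocurves}, with abelian
varieties in place of tori, would include the conjecture that every simply
connected Calabi--Yau manifold contains a rational curve.

The proof uses the minimal model program \cite{bchm} and a recent theorem of
Z.~Xu on rational curves in Fano varieties (Theorem \ref{xu}). The rescaling in
Proposition \ref{proper} is the one by which Jelonek and Laso\'n bound the degree
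of uniruledness of $\s_f$ in \cite{la}. Pulling a logarithmic volume form back
to a family of punctured rational curves is an idea used by Keel and Yu
\cite{ky}. The passage from a trivial logarithmic tangent bundle to a group
action follows Winkelmann \cite{wi}.

\section{The sets $P_d$}

We will use the following characterization.

\begin{proposition}[\cite{la}, Proposition 1.8]\label{char}
For an irreducible affine variety $V$ and an integer $d$ the following
conditions are equivalent:
\begin{enumerate}
\item $V$ is covered by parametric curves of degree at most $d$,
\item the union of such curves contained in $V$ is dense in $V$,
\item there are an affine variety $W$ of dimension $\dim V-1$ and a dominant map
$\C\times W\to V$ of degree at most $d$ in the first variable.
\end{enumerate}
\end{proposition}

\begin{definition}
We denote by $P_d=P_d(X)$ the union of all parametric curves of degree at most
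$d$ contained in $X$.
\end{definition}

\begin{lemma}\label{pd}
The set $P_d$ is closed, and its irreducible components are $\C$-uniruled.
\end{lemma}

\begin{proof}
A point $x$ lies in $P_d$ if and only if some curve $x+c_1t+\dots+c_dt^d$ with
$c=(c_1,\dots,c_d)\neq0$ lies in $X$. So $P_d$ is constructible. After rescaling
$t$ we may take $c$ in the unit sphere, which is compact. Hence $P_d$ is closed
in the classical topology, and so in the Zariski topology. If $x$ lies on only
one component of $P_d$, then the curves through $x$ lie in this component. We
conclude by Proposition \ref{char}.
\end{proof}

\section{Logarithmic forms}

Let $V$ be a smooth variety, and let $\overline V$ be a smooth compactification
whose boundary $D$ is a simple normal crossing divisor. A covariant tensor on
$V$ is \textit{logarithmic} if it extends to a section of the corresponding
tensor power of $\Omega^1_{\overline V}(\log D)$. This does not depend on
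$\overline V$, and the pullback of a logarithmic tensor by a regular map is
logarithmic (\cite{ii}, Chapter 11). By a \textit{pluriform} on $V$ we mean a
nonzero section of $m(K_{\overline V}+D)$ for some $m\geq1$.

If $V$ has no pluriforms, then $\kk(V)=-\infty$. Otherwise $\kk(V)$ is the
transcendence degree of the field generated by ratios of pluriforms of equal
weight. The algebraic closure of this field in $\C(V)$ defines the
\textit{Iitaka fibration} $V\dashrightarrow S$. We recall two classical results.

\begin{theorem}[Iitaka \cite{ii}, Chapter 11]\label{iitaka}
Let $\kk(V)\geq0$, and let $\widetilde V\to V$ be a proper birational map from a
smooth variety on which the Iitaka fibration is regular. Then a very general
fiber of $\widetilde V\to S$ is irreducible and has $\kk=0$.
\end{theorem}

\begin{theorem}[Kawamata \cite{ka81}]\label{kawamata}
If $\kk(V)=0$, then the space of logarithmic $1$-forms on $V$ has dimension at
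most $\dim V$.
\end{theorem}

\begin{lemma}\label{invariant}
If a torus acts on a smooth variety $V$, then every pluriform on $V$ is
invariant.
\end{lemma}

\begin{proof}
It is enough to consider the torus $\C^*$. Let $\eta$ be the pullback of a
pluriform by the action map $V\times\C^*\to V$. Fix a point $v\in V$ and tangent
vectors at $v$. They define sections of the logarithmic tangent bundle of
$\overline V\times\p^1$ along $\{v\}\times\p^1$. The value of $\eta$ on them is a
regular function on $\p^1$, so it is constant.
\end{proof}

The next result is needed only in the case $\kk=-\infty$.

\begin{theorem}[Chen--Tseng \cite{ct}]\label{chentseng}
Let $D$ be a reduced simple normal crossing divisor on a smooth projective
variety $\overline V$, and let $C\not\subset D$ be an irreducible curve with
$(K_{\overline V}+D)\cdot C<0$. Then through a general point of $C$ passes a
rational curve whose normalization meets $D$ in at most one point.
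\end{theorem}

By blowing up the projective closure of $X$ at infinity we get a simple normal
crossing compactification $(\overline X,D)$, such that $D$ is the support of an
effective ample divisor $H$. Take a small rational $\epsilon>0$ and a general
effective $\Q$-divisor $H'\sim_\Q H$, and put
\begin{equation}\label{delta}
\Delta=D-\epsilon H+\epsilon H'\sim_\Q D.
\end{equation}
The pair $(\overline X,\Delta)$ is klt and $\Delta$ is big, so the results of
\cite{bchm} apply to $K_{\overline X}+D$.

\begin{proposition}\label{minus}
The variety $X$ is $\C$-uniruled if and only if $\kk(X)=-\infty$. In particular,
if $\kk(X)\geq0$, then $P_d\neq X$ for all $d$.
\end{proposition}

\begin{proof}
The line $\C$ has no pluriforms, so neither has a smooth cylinder $\C\times W$.
By Proposition \ref{char} a $\C$-uniruled variety has none either.

Let $\kk(X)=-\infty$. By \cite{bchm}, Theorem D, the divisor $K_{\overline X}+D$
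is not pseudoeffective. By \cite{bdpp} it is negative on a covering family of
irreducible curves. If $P_d\neq X$ for all $d$, then a very general curve of this
family meets every $P_d$ in a finite set. This contradicts Theorem
\ref{chentseng}.
\end{proof}

\section{Horizontal hypersurfaces}

\begin{definition}
Let $\kk(X)\geq0$. An irreducible hypersurface in $X$ is \textup{vertical} if
some pluriform on $X$ vanishes on it, and \textup{horizontal} otherwise.
\end{definition}

A horizontal hypersurface dominates the base of the Iitaka fibration. Indeed,
otherwise its image under a suitable pluricanonical map is cut by a hypersurface
which contains it but not the image of $X$. The equation of this hypersurface
gives a pluriform.

\begin{proposition}\label{removal}
Let $\kk(X)\geq0$. There is a $\C$-uniruled hypersurface $Z\subset X$, possibly
empty, such that every irreducible $\C$-uniruled hypersurface of the affine
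variety $X\setminus Z$ is vertical in $X\setminus Z$.
\end{proposition}

\begin{proof}
Put $X_0=X$. If $X_i$ contains an irreducible $\C$-uniruled hypersurface $H_i$
which is horizontal in $X_i$, put $X_{i+1}=X_i\setminus H_i$. This variety is
affine, because $X_i$ is smooth. The closure of $H_i$ in $X$ is $\C$-uniruled by
Proposition \ref{char}. So it is enough to show that the process stops.

Suppose it does not. The numbers $\kk(X_i)$ are nondecreasing and at most $n$.
After renumbering we may assume that they are all equal. Then all $X_i$ have the
same Iitaka fibration. Make it regular on a smooth proper modification
$\mu:\widetilde X\to X_0$, and let $V$ be a very general fiber. By Theorem
\ref{iitaka} the varieties $V_i=V\cap\mu^{-1}(X_i)$ satisfy $\kk(V_i)=0$ for all
$i$.

Each $H_i$ dominates the base, so $V\setminus V_i$ contains at least $i$ distinct
prime divisors. Fix a smooth projective compactification $\overline V$ of $V$.
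Every linear relation between the classes of these divisors in
$H^2(\overline V,\C)$ is the residue of a logarithmic $1$-form on $V_i$. Hence
$V_i$ carries at least $i-b_2(\overline V)$ linearly independent logarithmic
$1$-forms. For large $i$ this contradicts Theorem \ref{kawamata}.
\end{proof}

\chapter{The non-properness set of the evaluation map}

In this Chapter we study maps into $X$ from open subsets of affine spaces. We
show that evaluation at a point can fail to be proper only over a $\C$-uniruled
set, and we apply this to punctured rational curves.

Let $\T=(\C^*)^r$. Denote by $L_e$ the affine set of regular maps
$\theta:\T\to X$ whose coordinates are Laurent polynomials with all exponents in
$[-e,e]$, and put $\ev(\theta)=\theta(1)$. We prove:

\begin{theorem}\label{tori}
Let $0\leq\kk(X)<n$ and $r=n-\kk(X)$. Suppose that every irreducible
$\C$-uniruled hypersurface in $X$ is vertical. Then some $L_e$ has an
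irreducible component $L$, such that $\ev:L\to X$ is dominant and the
differential $d_1\theta$ is injective for general $\theta\in L$.
\end{theorem}

\section{The evaluation map}

Let $g$ be a polynomial on $\C^s$, let $\Sigma=\{g\neq0\}$, and fix a point
$o\in\Sigma$. Denote by $\Mor(g,d)$ the set of maps $\theta=p/g:\Sigma\to X$,
where $p:\C^s\to\C^N$ is a polynomial map of degree at most $d$. It is a closed
subset of the space of coefficients of $p$.

\begin{proposition}\label{proper}
The map $\ev:\Mor(g,d)\ni\theta\mapsto\theta(o)\in X$ is finite over
$X\setminus P_d$.
\end{proposition}

\begin{proof}
The map is affine, so it is enough to show that over $X\setminus P_d$ it is
proper in the classical topology. We may assume that $o=0$ and $g(0)=1$. Let
$\theta_k=p_k/g$ be a sequence such that $\Vert p_k\Vert\to\infty$ and
$x_k=\theta_k(0)\to x$. We have to show that $x\in P_d$.

Write the Taylor series $\theta_k=x_k+\sum_{i\geq1}c_{k,i}$, with $c_{k,i}$
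homogeneous of degree $i$. The polynomial $p_k$ is the part of $g\theta_k$ of
degree at most $d$. So it depends linearly on $x_k,c_{k,1},\dots,c_{k,d}$, and
therefore $\max_{i\leq d}\Vert c_{k,i}\Vert\to\infty$. Choose $\rho_k>0$ such that
$$\max_{1\leq i\leq d}\rho_k^i\Vert c_{k,i}\Vert=1.$$
Then $\rho_k\to0$. After passing to a subsequence we have
$\rho_k^ic_{k,i}\to c_i$ for $i\leq d$, and the polynomial map
$l=x+c_1+\dots+c_d$ is not constant.

Since $g(\rho_kz)\to1$, we get $p_k(\rho_kz)\to l(z)$, and so
$\theta_k(\rho_kz)\to l(z)$ for every $z\in\C^s$. Hence $l(\C^s)\subset X$. The
restriction of $l$ to a general line through $0$ is a parametric curve of degree
at most $d$ through $x$.
\end{proof}

\section{A log Calabi--Yau case}

An open subset of a variety is \textit{large} if its complement has codimension
at least two. A map $\gamma:\p^1\to U$ to a smooth variety is \textit{very free}
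if $\gamma^*T_U$ is ample. A normal projective variety $F$ is of \textit{Fano
type} if there is an effective $\Q$-divisor $\Theta$ such that $(F,\Theta)$ is klt
and $-(K_F+\Theta)$ is ample.

\begin{theorem}[Z.~Xu \cite{xu}, Theorem 1.1 and its corollary]\label{xu}
The smooth locus of a complex klt Fano variety of positive dimension contains a
very free rational curve.
\end{theorem}

\begin{corollary}\label{free}
Let $F$ be of Fano type and of positive dimension. Then every smooth large open
subset $U\subset F$ contains a very free rational curve.
\end{corollary}

\begin{proof}
By \cite{bchm}, Corollary 1.3.2, the anticanonical model $F\dashrightarrow F'$
exists. It is a birational contraction, and $F'$ is a klt Fano variety
(\cite{ps}, Lemma 2.8). So a large open subset of $F'$ is isomorphic to an open
subset of $U$. A general deformation of a very free curve in the smooth locus of
$F'$ avoids any given closed set of codimension at least two (\cite{ko},
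II.3.7).
\end{proof}

The following proposition is the main step.

\begin{proposition}\label{key}
Let $F$ be a variety of Fano type of dimension $r\geq1$. Let $B$ be a reduced big
divisor on $F$, such that $(F,B)$ is log canonical and $K_F+B\sim_\Q0$. Let
$j:F\setminus B\to X$ be a regular map, which is a locally closed embedding on a
large open subset of $F\setminus B$. Suppose that $j^{-1}(P_d)$ has codimension at
least two for every $d$. Then there is a dominant regular map
$(\C^*)^r\to F\setminus B$.
\end{proposition}

\begin{proof}
Choose a smooth large open set $U\subset F$, such that $B\cap U$ is smooth and $j$
embeds $U\setminus B$. We identify $U\setminus B$ with its image, which is open in
its closure $V\subset X$.

Let $\omega$ be a rational $m$-canonical form on $F$ with divisor $-mB$. Since
$(F,B)$ is log canonical, $\omega$ is a pluriform on $U\setminus B$. Fix $e$ such
that the coordinates of $j$ have poles of order at most $e$ along $B$.

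\medskip
\textit{Step 1. Curves with fixed punctures.}
By Corollary \ref{free} there are very free maps $\gamma:\p^1\to U$ with
$\gamma(0)\notin B$. Let $\mathcal H$ be a connected component of the space of
such maps, and put
$$k=\deg\gamma^*B=-\deg\gamma^*K_F,\qquad d=ek,\qquad
U'=(U\setminus B)\setminus P_d.$$
By assumption $U'$ is large in $F\setminus B$. The variety $\mathcal H$ is smooth
of dimension $r+k$. The map $\mathcal H\ni\gamma\mapsto\gamma'(0)\in T_U$ is
smooth, because $H^1(\p^1,\gamma^*T_U(-2))=0$ (\cite{ko}, II.3.5). So its image is
open. Hence there are $x\in U'$ and $\gamma_1,\dots,\gamma_r\in\mathcal H$, such
that $\gamma_i(0)=x$ and the vectors $\gamma_i'(0)$ form a basis of $T_xF$.

Consider the map $\mathcal H\ni\gamma\mapsto\gamma^*B\in|\mathcal O_{\p^1}(k)|=\p^k$.
Let $N_i$ be an irreducible component through $\gamma_i$ of its fiber. Then
$\dim N_i\geq r$. The divisor $\gamma_i^*B$ is given by a polynomial $g_i$ of
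degree at most $k$ with $g_i(0)\neq0$. Put $\Sigma_i=\{g_i\neq0\}\subset\C$.

Restriction to $\Sigma_i$ is an injective regular map $N_i\to\Mor(g_i^e,d)$. Let
$M_i$ be the closure of its image. All members of $M_i$ take values in $V$. By
Proposition \ref{proper} the evaluation at $0$ gives a finite map
$$M_i\cap\ev^{-1}(U')\to U'.$$
Its source contains $\gamma_i$ and has dimension at least $r$. So the dimension is
exactly $r$ and the map is surjective.

\medskip
\textit{Step 2. Multivalued vector fields.}
Let $\pi:W\to F$ be the normalization of $F$ in a finite Galois extension of
$\C(F)$ containing all fields $\C(M_i)$, and let $G$ be the Galois group. The
rational maps $q_i:W\dashrightarrow M_i$ are regular, finite and surjective over
$U'$. The formula
$$\xi_i(w)=q_i(w)'(0)$$
defines a regular section of $\pi^*T_U$ over $\pi^{-1}(U')$. Let $\Xi$ be the
finite set of all $G$-conjugates of $\xi_1,\dots,\xi_r$.

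The group $G$ is transitive on $\pi^{-1}(x)$. So at any point of this fiber every
vector $\gamma_i'(0)$ is the value of a member of $\Xi$. Hence $\Xi$ spans
$\pi^*T_U$ at a general point of $W$.

\medskip
\textit{Step 3. Behavior at infinity.}
We claim that every $\xi\in\Xi$ is a regular section of $\pi^*T_U(-\log B)$ at the
general point of every prime divisor $E\subset W$. If $\pi(E)\not\subset B$, then
$\pi(E)$ meets $U'$, and this was shown in Step 2. So let $\pi(E)\subset B$. It is
enough to consider $\xi=\xi_i$.

Choose a smooth dense open set $W^0\subset\pi^{-1}(U')$ which $q_i$ maps into the
image of $N_i$. Since the punctures do not move, we get a regular map
$$\Phi:W^0\times\Sigma_i\ni(w,t)\mapsto q_i(w)(t)\in U\setminus B.$$
The tensor $\Phi^*\omega$ is a logarithmic section of $\Sym^m\Omega^r$ on
$W^0\times\Sigma_i$. Contract each of its $m$ factors with $\partial/\partial t$
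and restrict to $t=0$. The result $\eta$ is a logarithmic section of
$\Sym^m\Omega^{r-1}$ on $W^0$.

Near the general point of $\pi(E)$ write $\omega=u\,\alpha^{\otimes m}$, where $u$
is a unit and $\alpha$ generates $\Omega^r_U(\log B)$. Then
$$\eta=(u\circ\pi)\,\bigl(\pi^*(\iota_\xi\alpha)\bigr)^m.$$
Near a general point of $E$ the map $\pi$ has the form
$(z_1,\dots,z_r)\mapsto(z_1^a,z_2,\dots,z_r)$ in analytic coordinates, so there
$\pi^*\Omega^1_U(\log B)=\Omega^1_W(\log E)$. As $\eta$ is logarithmic,
$\iota_\xi\alpha$ is a regular section of $\pi^*\Omega_U^{r-1}(\log B)$.
Contraction with $\alpha$ identifies $T_U(-\log B)$ with
$\Omega_U^{r-1}(\log B)$, and the claim follows.

\medskip
\textit{Step 4. The cover is unramified.}
Choose $\zeta_1,\dots,\zeta_r\in\Xi$ which are independent at a general point. By
Step 3 the value of $\omega$ on $(\zeta_1\wedge\dots\wedge\zeta_r)^{\otimes m}$ is
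a nonzero rational function without poles on the normal projective variety $W$.
So it is a nonzero constant. Thus $\zeta_1,\dots,\zeta_r$ form a frame of
$\pi^*T_U(-\log B)$ at the general point of every prime divisor.

The coefficients of any member of $\Xi$ in this frame have no poles, so they are
constant as well. Consequently two members of $\Xi$ which agree along a prime
divisor are equal.

Replace $W$ by its quotient by the kernel of the action of $G$ on $\Xi$. The
members of $\Xi$ descend, and now $G$ acts faithfully on $\Xi$. If $\sigma\in G$
fixes a prime divisor pointwise, then every $\xi\in\Xi$ agrees with its conjugate
by $\sigma$ along this divisor. Hence $\sigma=1$. This shows that $\pi$ is
\'etale in codimension one.

\medskip
\textit{Step 5. The torus.}
Let $B_W$ be the reduced preimage of $B$. By Steps 3 and 4 the sections $\zeta_i$
are vector fields on a large open subset of $W$, tangent to $B_W$. Since $W$ is
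normal, they extend to derivations of $\mathcal O_W$ which preserve the ideal of
$B_W$. So they lie in the Lie algebra of the connected algebraic group
$\mathbb G=\Aut^0(W,B_W)$. In particular $\mathbb G$ has an open orbit, and this
orbit is disjoint from $B_W$.

The divisor $B_W$ is big, so for some $a$ the finite dimensional space
$H^0(W,\mathcal O_W(aB_W))$ generates the field $\C(W)$. The group $\mathbb G$ acts
faithfully on this space, so it is linear. It does not contain the additive
group. Otherwise $j\circ\pi$ would map general orbits of that group to parametric
curves, and a general point of $U\setminus B$ would lie in $\bigcup_dP_d$,
contrary to the assumption.

Hence $\mathbb G$ is a torus. It is commutative and acts faithfully, so it acts
freely on the open orbit. This orbit is therefore isomorphic to $(\C^*)^r$, and
the restriction of $\pi$ to it is the required map.
\end{proof}

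\section{The general case}

\begin{proof}[Proof of Theorem \ref{tori}]
Take $(\overline X,D)$ and $\Delta$ as in \eqref{delta}. By \cite{bchm}
(Theorem 1.2 and Corollary 3.9.2) the pair $(\overline X,\Delta)$ has a good
minimal model $\overline X\dashrightarrow Y$. Denote by $D_Y,\Delta_Y$ the images
of $D,\Delta$. The map is a birational contraction, which is negative for
$K_{\overline X}+\Delta\sim_\Q K_{\overline X}+D$. Hence:
\begin{enumerate}
\item $(Y,\Delta_Y)$ is klt, $(Y,D_Y)$ is log canonical, and
$D_Y\sim_\Q\Delta_Y$ is big.
\item There are a map $f:Y\to S$ with connected fibers onto a normal projective
variety of dimension $\kk(X)$, and an ample $\Q$-divisor $A$ on $S$, such that
$K_Y+D_Y\sim_\Q f^*A$. Pluriforms on $X$ of sufficiently divisible weight $m$ are
pullbacks of sections of $mA$.
\item The inverse map identifies a large open subset $Y^0$ of $Y\setminus D_Y$
with an open subset of $X$.
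\end{enumerate}

Let $F$ be a very general fiber of $f$, let $B=D_Y|_F$ and $F^0=F\cap Y^0$. Then
$F$ is normal and irreducible of dimension $r$, the divisor $B$ is reduced and
big, $(F,B)$ is log canonical, and $K_F+B\sim_\Q0$.

Write $\Delta_Y|_F\sim_\Q A'+E'$ with $A'$ ample and $E'$ effective. For small
rational $\delta>0$ the divisor $\Theta=(1-\delta)\Delta_Y|_F+\delta E'$ shows that
$F$ is of Fano type. The set $F^0$ is large in $F\setminus B$. Since $X$ is affine
and $F$ is normal, the embedding $F^0\subset X$ extends to a regular map
$j:F\setminus B\to X$.

We check the last assumption of Proposition \ref{key}. By Proposition \ref{minus}
we have $P_d\neq X$. A component of $P_d$ of codimension one is $\C$-uniruled by
Lemma \ref{pd}, so it is vertical. By (2) its intersection with $Y^0$ does not
dominate $S$, so it misses $F^0$. The other components meet $F^0$ in codimension
at least two. Since $F$ is very general, this holds for all $d$ at once.

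Proposition \ref{key} now gives a regular map $\T\to X$ whose image contains a
dense open subset of $F^0$. Compose it with translations of $\T$. We see that a
general point of $F^0$ equals $\theta(1)$ for some $\theta\in\bigcup_eL_e$ with
$d_1\theta$ injective.

Injectivity of $d_1\theta$ is an open condition. Consider the countably many
components of the sets $L_e$ on which it holds generically. If none of them
dominated $X$, then a very general point of a very general fiber $F^0$ would lie
outside all their images. This is a contradiction.
\end{proof}

\section{Remarks}

Theorem \ref{xu} is needed only because the minimal model may be singular. If
$K_{\overline X}+D$ is nef, then we can take $Y=\overline X$. In this case $F$ is
smooth, and it contains very free curves by Zhang's theorem \cite{zh}.

\chapter{Torus actions}

The torus $\T$ acts by translations on the space of maps found in Theorem
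\ref{tori}. In this Chapter we show that, away from the non-properness set of the
evaluation map, the normalization of this space is an \'etale cover of $X$. Then
we deduce Theorem \ref{main} and its corollaries.

\section{The space of tori is an \'etale cover}

We begin with a simple observation.

\begin{lemma}\label{closed}
Let a torus act on an affine variety $M$, and let $h:M\to X$ be a regular map
with finite fibers. If the orbit of $y\in M$ is not closed, then a parametric
curve in $X$ passes through $h(y)$.
\end{lemma}

\begin{proof}
By the Hilbert--Mumford criterion there is a one-parameter subgroup $\lambda$,
such that $\lim_{t\to0}\lambda(t)y$ exists and lies outside the orbit. Then
$t\mapsto h(\lambda(t)y)$ extends to a nonconstant polynomial map.
\end{proof}

\begin{theorem}\label{etale}
Under the assumptions of Theorem \ref{tori} let $\widetilde L$ be the
normalization of $L$, and let $Z=\s_{\ev}$ be the set of points at which
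$\ev:\widetilde L\to X$ is not proper. Then $Z$ is a $\C$-uniruled hypersurface or
it is empty. The variety $M=\ev^{-1}(X\setminus Z)$ is $\T$-invariant, and
$\ev:M\to X\setminus Z$ is finite and \'etale.
\end{theorem}

\begin{proof}
The torus acts on $L_e$ by $(s\theta)(t)=\theta(st)$. It is connected, so it acts
on $L$ and on $\widetilde L$. The map corresponding to $y\in\widetilde L$ is
$$\theta_y(t)=\ev(ty).$$

\textit{Step 1. Invariant subsets.}
We have $L_e\subset\Mor((t_1\cdots t_r)^e,d)$ with $d=2re$. By Proposition
\ref{proper} the map $\ev$ is generically finite and $Z\subset P_d\neq X$. The
non-properness set of a dominant generically finite map of affine varieties is a
hypersurface or it is empty (\cite{je}, Theorem 3.8). So the components of $Z$
are components of $P_d$. They are $\C$-uniruled, hence vertical. Taking a product
we get a pluriform $\omega$ on $X$, of some weight $m$, which vanishes on $Z$.

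By Lemma \ref{invariant} the pluriform $\ev^*\omega$ on the smooth locus of
$\widetilde L$ is $\T$-invariant. So every prime divisor on which it vanishes is
invariant. This applies to the components of $\ev^{-1}(Z)$. Therefore $M$ is
invariant. It is a normal affine variety, finite and surjective over
$X\setminus Z$.

Let $R\subset M$ be the set of points at which $\ev$ is not \'etale. By purity of
the branch locus (\cite{sga}, X.3.1) it has pure codimension one. The form
$\ev^*\omega$ vanishes on it, so every component of $R$ is invariant. We have to
show that $R$ is empty.

\medskip
\textit{Step 2. Two tori through one point.}
We claim that for very general $x\in X$ and distinct $y,y'\in\ev^{-1}(x)$ there is
a matrix $A\in\GL_r(\Q)$, $A\neq1$, such that
\begin{equation}\label{comm}
d_1\theta_{y'}=d_1\theta_y\circ A.
\end{equation}

Let $\psi$ be a rational map on $X$ given by ratios of pluriforms, whose image has
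dimension $n-r$. We take $x$ outside $Z$, $\ev(R)$ and all the sets $P_d$. We
require that $\psi$ be regular and of rank $n-r$ at $x$. We also require that
distinct points $y$ over $x$ give distinct maps $\theta_y$, and that all
$d_1\theta_y$ be injective.

The orbit $\T y$ is closed by Lemma \ref{closed}. It is disjoint from $R$, and the
stabilizer of $y$ is finite. Hence $\theta_y:\T\to X\setminus Z$ is finite and
unramified. Its image $V$ is closed and irreducible of dimension $r$. By Lemma
\ref{invariant} the map $\psi$ is constant on $V$. So near $x$ the variety $V$
coincides with the fiber of $\psi$, which is smooth of dimension $r$. In
particular $\theta_{y'}$ has the same image $V$, and $x$ is a smooth point of $V$.

Lift $\theta_y$ and $\theta_{y'}$ to the normalization $V^\nu$. A dominant
unramified map from an irreducible variety to a normal one is \'etale
(\cite{sga}, I.9.5). So both lifts are finite \'etale covers. Let $\T'$ be the
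connected component of $\T\times_{V^\nu}\T$ which contains $(1,1)$. It is a
connected finite \'etale cover of $\T$, so it is a torus, and we take $(1,1)$ as
its neutral element.

A regular map between tori which preserves neutral elements is a homomorphism.
Thus the projections $p,p':\T'\to\T$ are isogenies, and
$\theta_y\circ p=\theta_{y'}\circ p'$. Now \eqref{comm} holds with
$A=d_1p\circ(d_1p')^{-1}\in\GL_r(\Q)$. If $A=1$, then $p=p'$ and so
$\theta_y=\theta_{y'}$, which we have excluded.

\medskip
\textit{Step 3. Ramification gives a hypersurface of fixed points.}
Suppose that $E$ is a component of $R$. Let $q:W\to M$ be the normalization of $M$
in a Galois closure of $\C(M)$ over $\C(X)$, and let $E_W$ be a prime divisor over
$E$. Since $\ev$ is ramified along $E$, the inertia group of $E_W$ contains an
element $\sigma$ with $q\circ\sigma\neq q$. This element fixes $E_W$ pointwise.

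The linear maps $J(w)=d_1\theta_{q(w)}$ form a regular map from the trivial bundle
of rank $r$ on $W$ to the pullback of $T_X$. By Step 2, for very general $w$ we
have $J(\sigma w)=J(w)A$ for some $A\in\GL_r(\Q)\setminus\{1\}$. There are only
countably many such matrices, so one of them occurs on a Zariski dense set. With
this $A$ the equality holds on the whole of $W$. In particular
$$J(w)(A-1)=0\quad\text{for }w\in E_W.$$

The image of $A-1$ contains a nonzero integral vector. Let $\lambda$ be the
corresponding one-parameter subgroup of $\T$. For every $y\in E$ the derivative of
$t\mapsto\ev(\lambda(t)y)$ vanishes at $t=1$. Since $E$ is invariant, it vanishes
at every $t$. The fibers of $\ev$ are finite, so $\lambda$ fixes $E$ pointwise. On
the other hand $\lambda$ acts nontrivially on $M$, because $d_1\theta_y$ is
injective for general $y$.

\medskip
\textit{Step 4. There is no such hypersurface.}
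Linearize the action of the unit circle near a general point of $E$. In suitable
analytic coordinates
$$\lambda(t)(z_1,z_2,\dots,z_n)=(t^az_1,z_2,\dots,z_n),\qquad a\neq0.$$
Write $\ev^*\omega=h(z)(dz_1\wedge\dots\wedge dz_n)^{\otimes m}$, with $h\neq0$
holomorphic. A term of degree $b\geq0$ in $z_1$ is multiplied by $t^{a(b+m)}$, and
$a(b+m)\neq0$. So $\ev^*\omega$ is not invariant, contrary to Step 1. Hence $R$ is
empty.
\end{proof}

We are ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{minus} we have $\kk(X)\geq0$. Let $Z_1$ be the hypersurface
from Proposition \ref{removal}. Put $X_1=X\setminus Z_1$ and $r=n-\kk(X_1)$. If
$r=0$, we take $Z=Z_1$ and $X'=X_1$.

Otherwise we apply Theorems \ref{tori} and \ref{etale} to $X_1$. We get a
$\C$-uniruled hypersurface $Z_2\subset X_1$, possibly empty, and a connected finite
\'etale cover $X'\to X_1\setminus Z_2$ with an action of $\T$. The set
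$Z=Z_1\cup Z_2$ is a hypersurface in $X$, and it is $\C$-uniruled by Proposition
\ref{char}. General stabilizers are finite. After dividing $\T$ by the finite
kernel, the action becomes effective.

By Lemma \ref{invariant} ratios of pluriforms on $X\setminus Z$ pull back to
invariant functions on $X'$. Therefore
$$n-r=\kk(X_1)\leq\kk(X\setminus Z)\leq n-r.$$
So equality holds, and $X_1$ and $X\setminus Z$ have the same Iitaka fibration.
By Step 2 of the last proof there are closed orbits of dimension $r$. Such orbits
form an open set. The Iitaka fibration is constant on general orbits and its
general fibers are irreducible of dimension $r$, which gives the last assertion.
\end{proof}

\section{Varieties with few parametric curves}\label{cons}

\begin{proof}[Proof of Corollary \ref{nocurves}]
We have $\kk(X)\geq0$ by Proposition \ref{minus}, and the hypersurface $Z$ in
Theorem \ref{main} is empty. By Lemma \ref{closed} all orbits in $X'$ are closed,
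so they are the fibers of the affine quotient map. The general fiber has
dimension $r$, so every fiber has dimension at least $r$. Hence all stabilizers
are finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
The two cases exclude each other, since a parametric curve lifts to every finite
\'etale cover, and a torus contains none. Suppose that (1) fails. By Theorem
\ref{main} a torus of dimension $n$ acts effectively on a connected finite
\'etale cover $X'$ of $X$. Its general orbit is open and closed, so
$X'\cong(\C^*)^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euler}]
The Euler characteristic is multiplicative in finite \'etale covers. For a
variety with a torus action it equals the Euler characteristic of the set of
fixed points. So the first assertion follows from Corollary \ref{nocurves}.

Now let $0\leq\kk(X)\leq2$, and suppose that $X$ contains no $\C$-uniruled
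hypersurface. Then all sets $P_d$ have codimension at least two. A torus of
dimension $r=n-\kk(X)\geq1$ acts effectively on a cover $X'$ of $X$. It has a fixed
point $y$, because $\chi(X')\neq0$. The weights of $T_yX'$ span a lattice of rank
$r$.

Choose a nontrivial one-parameter subgroup $\lambda$ orthogonal to $r-1$ linearly
independent weights. It has at least one and at most $n-r+1\leq3$ nonzero weights
on $T_yX'$, counted with multiplicity. After replacing $\lambda$ by its inverse if
necessary, at least one of them is positive and at most one is negative.

By the Bia\l ynicki-Birula decomposition \cite{bb}, the points $z\in X'$ which are
not fixed by $\lambda$, and for which $\lim_{t\to0}\lambda(t)z$ exists, form a set
of codimension at most one. The curves $t\mapsto\lambda(t)z$ are polynomial of
bounded degree. So the image of this set in $X$ lies in some $P_d$, which is a
contradiction.
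\end{proof}

\section{Remarks}

Theorem \ref{main} produces $\C$-uniruled hypersurfaces, but it does not tell how
many there are. The surface $\{xy\neq1\}$ contains exactly two parametric curves,
while many log K3 surfaces contain infinitely many \cite{cz}.

\begin{question}
Let $\kk(X)=0$, and suppose that the union of all parametric curves in $X$ is not
Zariski dense. Does $X$ contain an open subset which is a finite \'etale quotient
of a torus?
\end{question}

Smoothness of $X$ is used to ensure that the map $j$ in Proposition \ref{key}
contracts no divisor, and again in the purity of the branch locus.

\begin{question}
Does Theorem \ref{main} hold for normal affine varieties, with covers that are
\'etale in codimension one?
\end{question}

\end{document}
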